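\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[The order of the first nonzero Melnikov function]{Bounding the order of the first nonzero Melnikov function: the infinitesimal center problem for moving centers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a real polynomial system $\omega_0=0$ with a nondegenerate center $p$, and its deformation $\omega_0+\epsilon\omega=0$ by any real polynomial form with $\omega(p)\neq0$. We prove that the order $\mu$ of the first nonzero Melnikov function is at most $Cn^3$, where $n$ bounds the degrees and $C$ is an absolute constant. No genericity of $\omega_0$ is assumed.

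We also solve the infinitesimal center problem for these deformations. The center survives if and only if the deformation has a continuous symmetry, in which case it is integrable by quadratures, or is rationally reversible. For a Hamiltonian of degree $q$ we get $\mu\le 12q(q+n)^2$. This gives explicit bounds, independent of $\mu$, for the number of limit cycles born from the period annulus.
\end{abstract}
\maketitle

\section{Introduction and main results}

Let $\omega_0$ and $\omega$ be polynomial one-forms on $\C^2$. We are concerned with the linear deformation, or \emph{pencil},
\begin{equation}\label{pencil}
\omega_0+\epsilon\omega=0.
\end{equation}
The degree of a form is the largest degree of its coefficients. We assume that $\omega_0$ has a \emph{nondegenerate center} at a point $p$. This means that $\omega_0=U\,dF$ near $p$, where $U$ is a holomorphic unit and $F$ is holomorphic with a Morse critical point at $p$. By the Poincar\'e--Lyapunov theorem, this includes every real center with nondegenerate linear part. The main example is the Hamiltonian one,
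\begin{equation}\label{ham}
dF+\epsilon\omega=0,\qquad F\in\C[x,y].
\end{equation}

Let $\gamma(t)\subset\{F=t\}$ be the cycle vanishing at $p$. In the coordinate $t$ on a transversal, the holonomy of \eqref{pencil} along $\gamma$ is $t+\Delta(t,\epsilon)$, where
$$
\Delta(t,\epsilon)=\sum_{j\ge1}M_j(t)\epsilon^j .
$$
The \emph{order} $\mu$ is the least $j$ for which the Melnikov function $M_j$ is not identically zero, with $\mu=\infty$ if $\Delta\equiv0$. It does not depend on the transversal. The \emph{infinitesimal center problem} asks for which deformations $\Delta\equiv0$. The \emph{infinitesimal Hilbert 16th problem} asks how many limit cycles are born otherwise, see \cite{ABCM}.

Both problems lead to the question of how large a finite $\mu$ can be. For \eqref{ham}, the algorithm of Fran\c coise \cite{F}, extended by Gavrilov \cite{G}, expresses $M_\mu$ by iterated integrals of length at most $\mu$, but it has no stopping rule. Binyamini, Novikov and Yakovenko \cite{BNY} bounded the number of zeros of $M_1$ explicitly. Benditkis and Novikov \cite{BN} did the same for $M_\mu$, with a bound depending on $\mu$, and pointed out the difficulty of estimating $\mu$. The recent preprint \cite{O} gives a bound for the number of limit cycles in terms of the degree alone. That bound is not effective, and we do not use it.

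Marde\v si\'c, Novikov, Ortiz-Bobadilla and Pontigo-Herrera \cite{MNOP1} bounded the \emph{length} of $M_\mu$ by a topological invariant of $(F,\gamma)$, the orbit depth. They later found that this invariant can be infinite \cite{MNOP2}. They also showed that the vanishing of finitely many $M_j$ lowers the length, measured on the orbit of $\gamma$, of all the others \cite{MNOP3}. These results do not bound $\mu$.

The infinitesimal center problem was solved by Ilyashenko \cite{I} for generic $F$ and $\deg\omega<\deg F$. Its analogues for zero-dimensional cycles and for real polynomial Abel equations were solved in \cite{ABCM} and \cite{P}.

Here we bound $\mu$ by a polynomial in the degree, and solve the infinitesimal center problem, for an arbitrary nondegenerate center and perturbations of arbitrary degree. We need one open and dense condition on the value $\omega(p)$.

\subsection{Moving centers and symmetries of a pencil}

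\begin{definition}\label{def:moves}
The form $\omega$ \emph{moves the center} $p$ if $\omega(p)\ne0$ and the Hessian of $F$ at $p$ is nonzero on the line $\ker\omega(p)$.
\end{definition}

At a real center the Hessian is definite. So for real systems the condition is simply $\omega(p)\neq0$.

A \emph{symmetry} of the pencil is a local biholomorphism $\varsigma$ such that $\varsigma^*\omega_0=\lambda\omega_0$ and $\varsigma^*\omega=\lambda\omega$ with the same meromorphic factor $\lambda$. An \emph{infinitesimal symmetry} is a holomorphic vector field whose flow consists of symmetries.

\begin{definition}\label{def:types}
The pencil \eqref{pencil} is \emph{Lie symmetric} if it has a nonzero infinitesimal symmetry on some open subset of $\C^2$. It is \emph{rationally reversible at $p$} if
$$
c\,\omega_0=\Psi^*\tilde\omega_0,\qquad c\,\omega=\Psi^*\tilde\omega,\qquad \Psi\circ\varsigma=\Psi,
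$$
for a dominant rational map $\Psi:\C^2\dashrightarrow\C^2$, rational one-forms $\tilde\omega_0,\tilde\omega$, a rational function $c\not\equiv0$, and a germ of biholomorphism $\varsigma\ne\id$ fixing $p$.
\end{definition}

\subsection{Main results}

\begin{theorem}\label{main}
There is an effectively computable absolute constant $C$ with the following property. Let $\omega_0,\omega$ have degree at most $n$, let $p$ be a nondegenerate center of $\omega_0$, and assume that $\omega$ moves $p$.
\begin{enumerate}
\item[(i)] Either $\Delta\equiv0$, or $\mu\le Cn^3$.
\item[(ii)] $\Delta\equiv0$ if and only if the pencil is Lie symmetric or rationally reversible at $p$.
\item[(iii)] In the Lie symmetric case every equation of the pencil has a Liouvillian first integral. In the reversible case $\varsigma$ is an algebraic involution whose fixed points form a curve through $p$.
\end{enumerate}
\end{theorem}

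In the Hamiltonian case we can be more explicit. Define rational functions
\begin{equation}\label{kappa}
\kappa_0=\frac{d\omega}{dF\wedge\omega},\qquad \kappa_{j+1}=\frac{d\kappa_j\wedge\omega}{dF\wedge\omega}.
\end{equation}

\begin{theorem}\label{mainham}
Let $F$ be a polynomial of degree $q$ with a Morse critical point $p$. Let $\omega$ be a form of degree at most $n$, $n\ge1$, which moves $p$. The following are equivalent for the deformation \eqref{ham}.
\begin{enumerate}
\item[(a)] $\Delta\equiv0$.
\item[(b)] $M_j\equiv0$ for all $j\le12q(q+n)^2$.
\item[(c)] $\kappa_j$ is holomorphic at $p$ for all $j\le 6q(q+n)^2$.
\item[(d)] Either $dF\wedge d\kappa_0\equiv0$, or $F$ and $\omega$ are pull-backs of a rational function and a rational form by a dominant rational map $\Psi:\C^2\dashrightarrow\C^2$ which is invariant under a nontrivial involution fixing $p$.
\end{enumerate}
\end{theorem}

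In the first case of (d), $\exp(-\int\kappa_0\,dF)$ is an integrating factor for the whole pencil. Condition (c) decides the center problem without any integration.

\begin{corollary}\label{cor:cycles}
Let $F$ and $\omega$ be real, of degrees $q$ and at most $n$. Let $p$ be a real nondegenerate center with $\omega(p)\ne0$, and suppose that $\Delta\not\equiv0$. Then $M_\mu$ has length at most $12q(q+n)^2$. The number of its zeros on the period annulus of $p$ is at most
$$
2^{2^{E}},\qquad E=(q+n)^{C'q(q+n)^2},
$$
where $C'$ is an effectively computable absolute constant. The same number bounds the limit cycles of \eqref{ham} born from any compact part of the annulus.
\end{corollary}

\begin{proof}[Proof assuming Theorem~\ref{mainham}]
The length is at most $\mu$ by \cite{G}. By the main theorem of \cite{BN}, the zeros, and hence the limit cycles, are bounded by $2^{2^{E}}$ with $E=(q+n)^{O(\mu)}$ and a computable implied constant. Now use $\mu\le12q(q+n)^2$.
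\end{proof}

Call $F$ \emph{generic} if its critical points are Morse with distinct values and its top homogeneous part has no multiple factors. For such $F$ the results extend to other cycles, and the number of limit cycles is polynomial in $n$.

\begin{corollary}\label{cor:generic}
Let $F$ be generic of degree $q$, and let $\omega$, of degree at most $n$, move at least one critical point $p$. Let $\delta(t)$ be any loop whose monodromy orbit spans $H_1(F^{-1}(t),\Q)$. Then Theorem~\ref{mainham} holds with $\Delta$ and $M_j$ taken along $\delta$. If $F,\omega$ are real, $\delta(t)$ is a family of real ovals and $\Delta\not\equiv0$, then $M_\mu$ has at most $C(q)n^3$ zeros on this family, with explicit $C(q)$.
\end{corollary}

\begin{proof}[Proof assuming Theorem~\ref{mainham}]
For generic $F$ the orbit of a vanishing cycle spans the homology, and a polynomial form with zero periods equals $h\,dF+dR$ with polynomial $h,R$, see \cite{I} and \cite[\S26]{IY}. Let $\mu_0$ be the least order over all loops of the fiber. If it is finite, then $M_{\mu_0}$ is an additive function of the loop, compatible with monodromy \cite[Section 3]{MNOP1}. It therefore cannot vanish identically on a loop whose orbit spans the homology. So $\delta$ and the cycle vanishing at $p$ both have order $\mu_0$, which proves the first claim.

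By \cite{F}, $M_\mu=\pm\int_\delta\eta_\mu$, where $\eta_1=\omega$, $\eta_j=h_jdF+dR_j$ and $\eta_{j+1}=h_j\omega$. We may take $\deg h_j\le\deg\eta_j$. Indeed, otherwise $d\eta_j=dh_j\wedge dF$ forces the top part of $h_j$ to be proportional to that of a power of $F$, and we subtract a multiple of this power. Thus $\deg\eta_\mu\le\mu n$. By \cite{BD}, the integral has at most $a(q)\mu n+b(q)$ zeros, with explicit $a$ and $b$.
\end{proof}

\begin{remark}\hfill
\begin{enumerate}
\item[(i)] Liouvillian integrability and algebraic reversibility are the two mechanisms that have been proposed to explain polynomial centers, see \cite{Z,GL}. Theorem~\ref{main} shows that they do explain every center which can be moved along a line of systems with a center.
\item[(ii)] We do not treat the case $\omega(p)=0$. It contains the classical center--focus problem for homogeneous nonlinearities: if $F=x^2+y^2$ and $\omega$ is homogeneous of degree $n\ge2$, the $M_j$ are, up to powers of $t$, the coefficients of the return map of $dF+\omega=0$. After the translation $x\mapsto x+\epsilon$, the same problem appears among moving centers of deformations that are nonlinear in $\epsilon$.
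\item[(iii)] No bound for $\mu$ can be independent of the degree: $\mu=n$ occurs in Example~\ref{ex:sharp}. We do not know the exact rate of growth.
\end{enumerate}
\end{remark}

\section{Sketch of the proof of Theorem~\ref{main}}

Near $p$, each leaf of $\omega=0$ meets each level curve of $F$ in two points. Exchanging them defines a holomorphic reflection $\sigma$. Let $m$ be the order at which $\sigma$ fails to be a symmetry of the pencil.

We first show that $\mu\le m$. After rescaling, the leaves of the pencil become circles centered on the mirror of $\sigma$. The leading part of $\Delta$ is then the integral of the leading asymmetric term over these circles. The idea is that of the classical theorem that an even function is determined by its means over circles centered on the mirror \cite[Ch.~VI]{CH}.

It remains to bound $m$, although $\sigma$ is in general transcendental. The pencil has rational differential invariants. If they are functionally dependent, there is a continuous symmetry, and we show that $m=\infty$. Otherwise $\sigma$ almost preserves two independent invariants, so it is close to an algebraic map $\tilde\sigma$ preserving them exactly. If $m>Cn^3$, B\'ezout's theorem forces $\tilde\sigma$ to be a symmetry. A comparison of branch curves then shows that $\sigma$ is a symmetry too.

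That an involution preserving enough rational functions must be algebraic is also the key to Christopher's classification of Li\'enard centers \cite{C}.

\section{The reflection $\sigma$ and the order of the first nonzero Melnikov function}

From now on $\omega$ moves $p$, and we take $p=0$ and $F(p)=0$. For a meromorphic germ $f$ at $p$, $\ord f$ is the multiplicity of its numerator minus that of its denominator, and $\ord 0=\infty$.

\begin{lemma}\label{lem:nf}
There are holomorphic coordinates $(u,v)$ centered at $p$ in which
\begin{equation}\label{nf}
F=u^2+v^2,\qquad \omega_0+\epsilon\omega=U\cdot\big(dF+\epsilon\,g(u,v)\,du\big),\qquad g(0)\neq0.
\end{equation}
\end{lemma}

\begin{proof}
Since $\omega(p)\ne0$, the form $\omega$ is a unit times $du_1$ for some local coordinate $u_1$. By Definition~\ref{def:moves}, $F$ has a nondegenerate critical point on the curve $u_1=0$. The Morse lemma with a parameter gives $F=f(u_1)+v^2$. As $F$ is Morse, $f(u_1)=u^2$ for a new coordinate $u=u(u_1)$.
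\end{proof}

Put
$$
\sigma(u,v)=(u,-v),\qquad T=\{v=0\},\qquad m=\ord(g-g\circ\sigma).
$$
Thus $\sigma$ is a symmetry exactly when $m=\infty$. We then say that $g$ is \emph{even}.

\begin{proposition}\label{prop:local}
If $m=\infty$, then $\Delta\equiv0$. If $m<\infty$, then $\mu\le m$.
\end{proposition}

\begin{proof}
Represent $\gamma$ by a real circle in the coordinates $(u,v)$, and use $T$ as a transversal. The reflection $\sigma$ fixes $T$ pointwise and exchanges the two halves of the circle. If $g$ is even, the holonomies along the two halves, from one point of $T$ to the other, therefore coincide. Hence $\Delta\equiv0$.

Let $m<\infty$. Write $g=g_++g_-$, with $g_+$ even and $g_-$ odd in $v$. Then $G_\lambda=\lambda^{-m}g_-(\lambda u,\lambda v)$ is holomorphic in $\lambda$, and $G_0$ is a nonzero homogeneous polynomial of degree $m$, odd in $v$. Near the unit circle consider
\begin{equation}\label{scaled}
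d(u^2+v^2)+e\,\big(g_+(\lambda u,\lambda v)+\nu\,G_\lambda(u,v)\big)\,du=0.
\end{equation}
Let $D(e,\lambda,\nu)$ be the increment of $u^2+v^2$ after one turn, starting at $(1,0)$. It is holomorphic for small $(e,\lambda,\nu)$. By the first paragraph it vanishes for $\nu=0$, so $D=\nu D_1$. Rescaling \eqref{nf} by $\lambda$ gives
$$
\Delta(\lambda^2,\lambda e)=\lambda^2D(e,\lambda,\lambda^m)=\lambda^{m+2}D_1(e,\lambda,\lambda^m).
$$
Suppose that $\mu>m$. Then $D_1(e,\lambda,\lambda^m)$ is divisible by $e^{m+1}$ for each small $\lambda>0$. Letting $\lambda\to0$, we see that $D_1(e,0,0)$ is divisible by $e^{m+1}$.

For $\lambda=0$, equation \eqref{scaled} reads
$$
d\big((u-c)^2+v^2\big)+e\nu\,G_0\,du=0,\qquad c=-e\,g(0)/2 .
$$
For $\nu=0$ its leaf through $(1,0)$ is the circle with center $(c,0)$ and radius $1-c$. By the Poincar\'e--Pontryagin formula in the parameter $\nu$, the function $D_1(e,0,0)$ is a unit times $e\,S(c,1-c)$, where
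$$
S(c,r)=\int_0^{2\pi}G_0(c+r\cos\phi,\,r\sin\phi)\;r\sin\phi\,d\phi .
$$
The polynomial $S$ is homogeneous of degree $m+1$. It is divisible by $r^2$, because $v$ divides $G_0$. So $S(c,1-c)$ has degree at most $m+1$, and vanishes to order at least $m$ at $c=0$ and at least $2$ at $c=1$. It is therefore zero, and $S\equiv0$ by homogeneity.

However, let $a\,u^{m-2k-1}v^{2k+1}$, $a\ne0$, be the term of $G_0$ of lowest degree in $v$. Then
$$
S(c,r)=a\,c^{m-2k-1}r^{2k+2}\int_0^{2\pi}\sin^{2k+2}\phi\,d\phi+O(r^{2k+3})\not\equiv0,
$$
a contradiction.
\end{proof}

\section{Symmetries which force $g$ to be even}

We show that each of three kinds of symmetry implies $m=\infty$. Note that \eqref{nf} has a unique singular point near $p$. It lies on $T$ and is given by
\begin{equation}\label{eps}
\epsilon=-\frac{2u}{g(u,0)} .
\end{equation}
The right-hand side is a local coordinate on $T$.

\begin{lemma}\label{lem:germ}
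If $\varsigma\ne\id$ is a germ of symmetry fixing $p$, then $\varsigma=\sigma$. In particular $g$ is even.
\end{lemma}

\begin{proof}
The factor $\lambda$ is a unit, since $\omega(p)\ne0$. So $\varsigma$ fixes the singular point \eqref{eps} for each small $\epsilon$, that is, it fixes $T$ pointwise. Now $u\circ\varsigma$ is a function of $u$, and $F\circ\varsigma$ is a function of $F$. Restricting to $T$ gives $u\circ\varsigma=u$ and $F\circ\varsigma=F$. Hence $v\circ\varsigma=\pm v$.
\end{proof}

The maps constructed later are not defined on a full neighborhood of $p$. A \emph{cone} is a set
$$
\{(u,v)=(u,su):\ 0<|u|<r_0,\ |s-s_0|<r_0\},
$$
with $r_0$ small. We call a holomorphic map $\tilde\sigma$ on a cone a \emph{near reflection} if $\tilde\sigma=\sigma+O(u^2)$. Such a map extends holomorphically to $u=0$ in the coordinates $(u,s)$. We pass to smaller cones without comment.

\begin{lemma}\label{lem:cone}
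If some near reflection is a symmetry, then $g$ is even.
\end{lemma}

\begin{proof}
Let $\tilde\sigma=(\tilde u,\tilde v)$ be this map. We may assume that $s_0\ne0,\pm i$. Put $\rho=u\sqrt{1+s^2}$, so that $F=\rho^2$. Both $(u,s)$ and $(\rho,s)$ are coordinates near $(0,s_0)$. Since $\tilde\sigma$ preserves the foliations $du=0$ and $d\rho=0$,
$$
\tilde u=\chi(u),\qquad F\circ\tilde\sigma=\psi(\rho)^2,
$$
where $\chi,\psi$ are holomorphic germs tangent to the identity. The forms $dF$ and $g\,du$ are multiplied by the same factor. Hence, for suitable branches of the roots,
\begin{equation}\label{branch}
g\Big(\chi(u),\sqrt{\psi(\rho)^2-\chi(u)^2}\Big)\,\chi'(u)=g\Big(u,\sqrt{\rho^2-u^2}\Big)\,\frac{\psi(\rho)\psi'(\rho)}{\rho}.
\end{equation}
This holds on an open subset of a small bidisc in the $(u,\rho)$-plane. It persists under analytic continuation along every path in the bidisc avoiding the zeros of the two radicands.

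If $\psi\ne\chi$, the left radicand does not vanish identically on the line $\rho=u$. A small loop around a generic point of this line changes the sign of the right root only. So $g$ is even.

If $\psi=\chi$, let $\rho\to u$ in \eqref{branch}. We get $\chi(u)/g(\chi(u),0)=u/g(u,0)$. As \eqref{eps} is a local coordinate, $\chi=\psi=\id$. Then $\tilde\sigma=\sigma$, and again $g$ is even.
\end{proof}

\begin{lemma}\label{lem:field}
Let $Z\subset\C^2$ be an algebraic curve. If the pencil has a nonzero infinitesimal symmetry $Y$ on the universal cover of $\C^2\setminus Z$, then $g$ is even.
\end{lemma}

\begin{proof}
Choose a point $(u_0,0)$, with $u_0\neq0$ small, near which $Z$ is contained in $T$. Near this point $Y$ is a multivalued field on $\{v\ne0\}$, and both $(u,v)$ and $(F,v)$ are coordinates. The function $Yu$ is constant along the curves $u=\mathrm{const}$, and $YF$ is constant along $F=\mathrm{const}$. So $Yu=b(u)$ and $YF=a(F)$, with $b$ holomorphic at $u_0$ and $a$ holomorphic at $u_0^2$. Thus
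$$
Y=b(u)\,\partial_u+\frac{a(u^2+v^2)-2u\,b(u)}{2v}\,\partial_v
$$
is meromorphic and $\sigma$-invariant. Since its Lie derivative multiplies $dF$ and $g\,du$ by the same factor,
\begin{equation}\label{Ylog}
Y\log g=a'(F)-b'(u).
\end{equation}
Therefore $\ell=\log g-\log g\circ\sigma$ satisfies $Y\ell=0$.

Suppose that $\ell=h(u)v^j+O(v^{j+1})$ with $h\not\equiv0$. Then $j\ge1$, and the coefficient of $v^{j-2}$ in $Y\ell$ gives $a(u^2)=2u\,b(u)$. Hence $Y$ is holomorphic and tangent to $T$, and $a'(u^2)-b'(u)=b(u)/u$. On $T$, equation \eqref{Ylog} becomes
$$
b(u)\left(\frac{g_u(u,0)}{g(u,0)}-\frac1u\right)=0 .
$$
The second factor is not identically zero, because $g(0)\ne0$. So $b\equiv0$, $a\equiv0$ and $Y=0$, a contradiction. Thus $\ell\equiv0$.
\end{proof}

\section{Rational invariants of the pencil}\label{sec:inv}

The following construction is Cartan's equivalence method for a pencil. It starts from the Blaschke curvature of a three-web, which was used for pencils of foliations by Lins Neto \cite{L}.

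Write $\omega_1=\omega$. By \eqref{nf}, $\omega_0\wedge\omega_1\not\equiv0$. So there are a unique rational form $\theta$ and a unique rational function $K$ with
$$
d\omega_i=\theta\wedge\omega_i\quad(i=0,1),\qquad d\theta=K\,\omega_0\wedge\omega_1 .
$$
If both $\omega_i$ are multiplied by $\lambda$, then $\theta$ becomes $\theta+d\lambda/\lambda$ and $K$ becomes $K/\lambda^2$.

Assume that $K\not\equiv0$. The form
$$
\theta+\frac{dK}{2K}=c_0\,\omega_0+c_1\,\omega_1
$$
does not depend on $\lambda$. It is not closed, so we can fix $j$ with $c=c_j\not\equiv0$. The forms $\alpha_i=c\,\omega_i$ do not depend on $\lambda$ either. They satisfy
$$
d\alpha_i=\theta'\wedge\alpha_i,\qquad\text{where}\quad\theta'=\theta+\frac{dc}{c}=A_0\alpha_0+A_1\alpha_1 .
$$
If $A_0$ and $A_1$ were both constant, we would have $d\theta=d\theta'=\theta'\wedge\theta'=0$. So one of them is not constant. Call it $I$, and write $dI=I_0\alpha_0+I_1\alpha_1$.

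We call the pencil \emph{rigid} if $K\not\equiv0$ and one of $A_0,A_1,I_0,I_1$, say $J$, satisfies $dI\wedge dJ\not\equiv0$. In that case put $f_1=I$, $f_2=J$, and define $f_3,\dots,f_6$ by
\begin{equation}\label{six}
\alpha_0=f_3\,df_1+f_4\,df_2,\qquad\alpha_1=f_5\,df_1+f_6\,df_2 .
\end{equation}
The construction is independent of coordinates and of $\lambda$. So every symmetry preserves $f_1,\dots,f_6$. Conversely, by \eqref{six}, a map preserving these six functions is a symmetry.

\begin{lemma}\label{lem:nonrigid}
The pencil is Lie symmetric if and only if it is not rigid. In that case $g$ is even, and each equation of the pencil has a Liouvillian first integral.
\end{lemma}

\begin{proof}
In a rigid pencil an infinitesimal symmetry annihilates $f_1$ and $f_2$, so it is zero. Now let the pencil be nonrigid. We work on the universal cover of the complement of an algebraic curve containing the zeros and poles of all the nonzero rational objects used.

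If $K\equiv0$, the forms $e^{-\int\theta}\omega_i$ are closed, say equal to $dw_i$. Then $w_0+\epsilon w_1$ is a Liouvillian first integral, and $\partial/\partial w_0$ is an infinitesimal symmetry.

If $K\not\equiv0$, then $A_0,A_1,I_0,I_1$ are locally functions of $I$. For $\alpha=\alpha_0+\epsilon\alpha_1$ we have
$$
d\alpha=(\epsilon A_0-A_1)\,\alpha_0\wedge\alpha_1,\qquad dI\wedge\alpha=(\epsilon I_0-I_1)\,\alpha_0\wedge\alpha_1 .
$$
The identity $\epsilon I_0-I_1\equiv0$ holds for at most one $\epsilon$, and then $I$ is a rational first integral. For any other $\epsilon$,
$$
d\alpha=\vartheta\wedge\alpha,\qquad\vartheta=\frac{\epsilon A_0-A_1}{\epsilon I_0-I_1}\,dI,\qquad d\vartheta=0,
$$
so $w=\int e^{-\int\vartheta}\alpha$ is a Liouvillian first integral. Fix one such $\epsilon$. In the local coordinates $(I,w)$, the coefficients of $\alpha_0$ and $\alpha_1$ depend on $I$ only. So $\partial/\partial w$ is an infinitesimal symmetry.

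In both cases $g$ is even by Lemma~\ref{lem:field}.
\end{proof}

The \emph{degree} of a rational function is the larger of the degrees of its numerator and denominator.

\begin{lemma}\label{lem:loss}
There is an absolute constant $L$ with the following property. Let the pencil be rigid, and put $N=2^Ln$. Then $f_1,\dots,f_6$ have degree at most $N$. If $m>(2L+1)N$, then
$$
\ord(f_i\circ\sigma-f_i)\ge m-2LN,\qquad i=1,\dots,6 .
$$
\end{lemma}

\begin{proof}
Work in the affine coordinates. The $f_i$ are computed from the coefficients of $\omega_0,\omega$ by at most $L$ operations, where $L$ is an absolute constant. Each operation is a linear combination of two functions, a product, a partial derivative, or the reciprocal of a nonzero function. It at most doubles the degree. So every intermediate function has degree at most $N$, and, if it is nonzero, its order lies between $-N$ and $N$.

Run the same computation on the germs $\omega_0$ and $\bar\omega=U\cdot(g\circ\sigma)\,du$. Say that two germs agree to order $k$ if their difference has order at least $k$. The inputs of the two computations agree to order $m$. Suppose that the arguments of an operation agree to order $k>N$. Then linear combinations agree to order $k$, derivatives to order $k-1$, and products to order $k-N$. Reciprocals exist in both computations and agree to order $k-2N$. So the outputs agree to order $m-2LN$.

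Finally, the pair $(\omega_0,\bar\omega)$ equals $(\sigma^*\omega_0,\sigma^*\omega)$ up to a common unit factor. The outputs of the second computation are therefore $f_i\circ\sigma$.
\end{proof}

\section{Approximate symmetries and proof of Theorem~\ref{main}}

In this section points are added in the affine coordinates of $\C^2$. A meromorphic germ of order $k$ equals $u^k$ times a unit in the coordinates $(u,s)$ near $(0,s_0)$, for all but finitely many $s_0$. We choose $s_0$ so that this holds for the finitely many nonzero germs under consideration.

\begin{lemma}\label{lem:bezout}
Let $f_j=P_j/Q_j$, $j=1,2,3$, be rational functions with $\deg P_j+\deg Q_j\le N_j$ and $df_1\wedge df_2\not\equiv0$. Let $\tilde\sigma$ be a near reflection preserving $f_1$ and $f_2$. If
$$
f_3\circ\tilde\sigma-f_3=O(u^M),\qquad M>N_1N_2N_3,
$$
then $\tilde\sigma$ preserves $f_3$.
\end{lemma}

\begin{proof}
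Suppose that it does not. Take a generic affine line $\tau\mapsto\tau z_0$ whose punctured germ at $p$ lies in the cone. Then $w(\tau)=\tilde\sigma(\tau z_0)$ is holomorphic at $\tau=0$. Consider the polynomials
$$
G_j(\tau,w)=P_j(w)\,Q_j(\tau z_0)-P_j(\tau z_0)\,Q_j(w)
$$
on $\C\times\C^2$, of degrees at most $N_j$. The germ $(\tau,w(\tau))$ lies in $\{G_1=G_2=0\}$. The map $\tilde\sigma$ is open, so the Jacobian of $(G_1,G_2)$ with respect to $w$ is nonzero at a generic point of this germ. Hence the germ is a branch of a one-dimensional irreducible component of $\{G_1=G_2=0\}$. This component has degree at most $N_1N_2$.

As the line is generic, $G_3(\tau,w(\tau))\not\equiv0$. By B\'ezout's theorem its order at $\tau=0$ is at most $N_1N_2N_3$. But this function equals
$$
Q_3(w(\tau))\,Q_3(\tau z_0)\,\big(f_3(w(\tau))-f_3(\tau z_0)\big)=O(\tau^M),
$$
a contradiction.
\end{proof}

\begin{proposition}\label{prop:exact}
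Let $f_1,\dots,f_6$ be rational functions of degree at most $N$, with $df_1\wedge df_2\not\equiv0$. If $\ord(f_i\circ\sigma-f_i)\ge16N^3$ for all $i$, then some near reflection preserves all the $f_i$.
\end{proposition}

\begin{proof}
Put $M=16N^3$, $f_i=P_i/Q_i$ and $\Phi=(f_1,f_2)$. Since $\ord(Q_i\circ\sigma)\le N$, the function $u^Nf_i(\sigma+u^{N+1}\eta)$ is holomorphic in $(u,s,\eta)$ near $(0,s_0,0)$. Taylor's formula gives, for vectors $h$ with $|h|/|u|^{N+1}$ small,
\begin{align}
f_i(\sigma+h)-f_i(\sigma)&=O\big(|u|^{-2N-1}|h|\big),\label{t1}\\
f_i(\sigma+h)-f_i(\sigma)-df_i(\sigma)h&=O\big(|u|^{-3N-2}|h|^2\big).\label{t2}
\end{align}
The Jacobian determinant of $\Phi$ is $R/(Q_1Q_2)^2$, where $R\ne0$ is a polynomial of degree at most $4N$. The entries of $(d\Phi)^{-1}$ are polynomials divided by $R$. So $d\Phi(\sigma)^{-1}=O(|u|^{-4N})$.

We solve $\Phi(\sigma+h)=\Phi$ with $h=u^{7N+3}\zeta$. Subtract $\Phi(\sigma)$ and multiply by $u^{-7N-3}d\Phi(\sigma)^{-1}$. By \eqref{t2}, the equation becomes
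$$
\zeta+O\big(|u|\,|\zeta|^2\big)=O\big(|u|^{M-11N-3}\big).
$$
Here $M>11N+3$, and both sides extend holomorphically to $u=0$. The implicit function theorem gives a solution $\zeta(u,s)=O(u^{M-11N-3})$. Thus $\tilde\sigma=\sigma+h$, with $h=O(u^{M-4N})$, is a near reflection preserving $f_1$ and $f_2$.

By \eqref{t1}, $f_i\circ\tilde\sigma-f_i=O(u^{M-6N-1})$ for every $i$. Since $M-6N-1>(2N)^3$, Lemma~\ref{lem:bezout} shows that $\tilde\sigma$ preserves $f_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(i) Let $\Delta\not\equiv0$. By Proposition~\ref{prop:local}, $\mu\le m<\infty$. By Lemma~\ref{lem:nonrigid} the pencil is rigid. Put $N=2^Ln$, and suppose that $m\ge16N^3+2LN$. Lemma~\ref{lem:loss} and Proposition~\ref{prop:exact} give a near reflection preserving $f_1,\dots,f_6$. It is a symmetry, so $m=\infty$ by Lemma~\ref{lem:cone}, a contradiction. Hence
$$
\mu\le m<(16+2L)\,2^{3L}\,n^3 .
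$$

(ii) By Proposition~\ref{prop:local}, $\Delta\equiv0$ if and only if $g$ is even. If the pencil is Lie symmetric, $g$ is even by Lemma~\ref{lem:nonrigid}. If it is rationally reversible, the germ $\varsigma$ preserves $c\,\omega_0$ and $c\,\omega$, so $g$ is even by Lemma~\ref{lem:germ}.

Conversely, let $g$ be even, and suppose that the pencil is not Lie symmetric. Then it is rigid, and the symmetry $\sigma$ preserves $f_1,\dots,f_6$. These functions generate a subfield of $\C(x,y)$ of transcendence degree two. By Castelnuovo's theorem on the rationality of unirational complex surfaces, this subfield is $\C(\Psi_1,\Psi_2)$ for some rational $\Psi_1,\Psi_2$. The map $\Psi=(\Psi_1,\Psi_2)$ is $\sigma$-invariant. By \eqref{six}, $c\,\omega_0$ and $c\,\omega$ are pull-backs by $\Psi$.

(iii) The first claim is part of Lemma~\ref{lem:nonrigid}. For the second, $\varsigma=\sigma$ by Lemma~\ref{lem:germ}, and $\Psi\circ\sigma=\Psi$ shows that $\sigma$ is algebraic.
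\end{proof}

\section{Alternative proof in the Hamiltonian case and Theorem~\ref{mainham}}

For \eqref{ham} the function $F$ is itself rational and $\sigma$-invariant. This allows a shorter argument with explicit constants. Here $U=1$ and $\omega=g\,du$. The derivation in \eqref{kappa} is
$$
\xi f=\frac{df\wedge\omega}{dF\wedge\omega}=\frac{1}{2v}\,\frac{\partial f}{\partial v},
$$
and $\kappa_j=\xi^{j+1}\log g$. The field $\xi$ is $\sigma$-invariant. So, for the odd germ $\ell=\log g-\log g\circ\sigma$ of order $m$,
\begin{equation}\label{odd}
\kappa_j-\kappa_j\circ\sigma=\xi^{j+1}\ell,\qquad\ord(\kappa_j-\kappa_j\circ\sigma)\ge m-2j-2 .
\end{equation}
The form $\theta$ of Section~\ref{sec:inv} is $\kappa_0\,dF$. Thus $dF\wedge d\kappa_0\equiv0$ means $K\equiv0$, and it implies $m=\infty$ by Lemma~\ref{lem:nonrigid}.

\begin{proposition}\label{prop:ham}
Under the assumptions of Theorem~\ref{mainham}, either $m\le12q(q+n)^2$ or $m=\infty$.
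\end{proposition}

\begin{proof}
Let $m>12q(q+n)^2$. We may assume that $dF\wedge d\kappa_0\not\equiv0$. Put $k=q+n-1$. By \eqref{kappa},
$$
\kappa_0=A/B,\quad\kappa_1=E/B^3,\qquad\deg A,\ \deg B\le k,\quad\deg E\le3k .
$$
Use polar coordinates $u=\rho\cos\phi$, $v=\rho\sin\phi$, and let $\nu=\ord\partial_\phi\kappa_0$. Up to a unit, $\partial_\phi\kappa_0$ is the Jacobian of $(F,\kappa_0)$. Its numerator has degree at most $3k$, so $\nu\le3k<m-2$. We can write
$$
\kappa_0=\Lambda_0(\rho)+\rho^\nu\Lambda(\rho,\phi),
$$
where $\Lambda_0$ is a Laurent polynomial, $\Lambda$ is holomorphic at $\rho=0$ for $\sin\phi\ne0$, and $\Lambda(0,\phi)$ is not constant.

By \eqref{odd}, $\Lambda(\rho,-\phi)-\Lambda(\rho,\phi)=O(\rho^{m-2-\nu})$. Near a generic value of $\phi$, the implicit function theorem solves $\Lambda(\rho,\tilde\phi)=\Lambda(\rho,\phi)$ with $\tilde\phi=-\phi+O(\rho^{m-2-\nu})$. This gives a near reflection $\tilde\sigma:(\rho,\phi)\mapsto(\rho,\tilde\phi)$ preserving $F$ and $\kappa_0$. Since
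$$
\xi=\frac1{2\rho}\,\partial_\rho+\frac{\cot\phi}{2\rho^2}\,\partial_\phi,
$$
we have $\partial_\phi\kappa_1=O(\rho^{\nu-2})$. Together with \eqref{odd}, this gives $\kappa_1\circ\tilde\sigma-\kappa_1=O(\rho^{m-4})$. As $m-4>q\cdot2k\cdot6k$, Lemma~\ref{lem:bezout} shows that $\tilde\sigma$ preserves $\kappa_1$.

In the coordinates $(F,\kappa_0)$ the components of $\xi$ are $(1,\kappa_1)$. So $\tilde\sigma$ preserves $\xi$ and its foliation $du=0$. Hence $u\circ\tilde\sigma=\chi(u)=u+O(u^2)$, and
$$
\kappa_0\Big(\chi(u),\sqrt{\rho^2-\chi(u)^2}\Big)=\kappa_0\Big(u,\sqrt{\rho^2-u^2}\Big).
$$
If $\chi\ne\id$, continue this identity around the line $\rho=u$, as in Lemma~\ref{lem:cone}. If $\chi=\id$, then $\tilde\sigma=\sigma$. In both cases $\kappa_0\circ\sigma=\kappa_0$, that is, $\partial_v\ell=0$. As $\ell$ is odd in $v$, it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainham}]
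By Propositions~\ref{prop:local} and~\ref{prop:ham}, both (a) and (b) are equivalent to $g$ being even.

The derivation $\xi$ preserves the ring of even holomorphic germs. So if $g$ is even, all $\kappa_j$ are holomorphic. If not, then $\ell=h(u)v^{2j+1}+O(v^{2j+3})$ with $h\not\equiv0$ and $2j+1\le m\le12q(q+n)^2$. Then $\xi^{j+1}\ell$ has a pole along $T$, and so does $\kappa_j$ by \eqref{odd}. This proves the equivalence with (c).

Condition (d) implies that $g$ is even, by Lemmas~\ref{lem:nonrigid} and~\ref{lem:germ}. Conversely, let $g$ be even and $dF\wedge d\kappa_0\not\equiv0$. Write $\omega=P\,dF+Q\,d\kappa_0$. The rational functions $F,\kappa_0,P,Q$ are $\sigma$-invariant. Castelnuovo's theorem, applied to the field they generate, gives $\Psi$.
\end{proof}

\section{Examples}

\begin{example}\label{ex:sharp}\textit{A moving center with $\mu=n$.}

Let $F=x^2+y^2$ and $\omega=g\,dx$, where $g=1+s\operatorname{Im}(x+iy)^n$ and $s\ne0$. Here $m=n$, so $\mu\le n$. We show that equality holds, so that Proposition~\ref{prop:local} is sharp.

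A first integral $\sum\epsilon^kR_k$ with $R_0=F$ is found from
$$
2\,\partial_\phi R_{k+1}=-g\,\partial_yR_k,
$$
where $\phi$ is the polar angle. This equation has a polynomial solution with zero circular means whenever the right side has zero circular means. By induction, the coefficient of $s^j$ in $R_k$ has parity $(-1)^j$ in $y$, and contains only harmonics $e^{i(an+b)\phi}$ with $a\equiv j\pmod2$ and $|b|\le k$.

Consider the coefficient of $s^j$ on the right side. For even $j$ it is odd in $y$. For odd $j$ its harmonics satisfy $|an+b|\ge n-k-1$. So its means vanish as long as $k+1<n$. Thus there is a first integral modulo $\epsilon^n$, and $\mu=n$.
\end{example}

\begin{example}\textit{Second order equations.}

Let $F=y^2+f(x)$, where the polynomial $f$ has a nondegenerate critical point at $0$. Let $\omega=g(x,y)\,dx$ with $g(0,0)\ne0$. Then $\sigma(x,y)=(x,-y)$. By Proposition~\ref{prop:local}, the center survives if and only if $g$ is even in $y$. Otherwise $\mu\le\deg g$, whatever the degree of $f$.

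The assumption $g(0,0)\ne0$ is needed. For $f=x^2$ and $g=xy$ the center survives because of the symmetry $x\mapsto-x$, although $g$ is odd in $y$.
\end{example}

\begin{example}\textit{Infinite orbit depth} \cite{MNOP2}.

Let $F=(x^2-1)(y^2-1)$, and let $\gamma$ be the oval around the origin. Its orbit depth is infinite, so \cite{MNOP1} gives no bound on the length of $M_\mu$. For every real form $\omega$ of degree $n$ with $\omega(0)\ne0$, Theorem~\ref{mainham} shows that either the center survives, or both the order and the length of $M_\mu$ are at most $48(n+4)^2$.
\end{example}

\end{document}
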